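\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\pp{\partial}
\def\ee{\epsilon}
\def\EE{\mathcal{E}}
\def\VV{\mathcal{V}}
\def\XX{\mathcal{X}}
\def\PP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cA{\mathcal{A}}
\def\HH{\mathcal{H}}
\def\wto{\rightharpoonup}
\def\im{\operatorname{Im}}
\title{Global attraction to solitary waves for nonlinear Schr\"odinger equations with self-consistent electromagnetic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear magnetic Schr\"odinger equation for a trapped charged particle, coupled to Maxwell's equations in $\RR^3$ for the field that the particle generates. The trap is either a planar film of any shape, or a three-dimensional container which is generic in the norm resolvent topology. We show that every solution bounded in the energy space converges weakly, as $t\to\infty$, to the set of standing waves at one energy level. The charge, the energy and the external potentials may be arbitrarily large, and no spectral hypothesis or Fermi golden rule is assumed. For each charge and generic external potentials, the limit is a single standing wave.
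\end{abstract}

\section{Introduction}

Let $\psi(x,t)$ be the wave function of a charged particle confined to a bounded set $\Omega\subset\RR^3$, and let $\phi$ and $A$ be the potentials of the field which it generates in the whole space. In the Coulomb gauge $\nabla\cdot A=0$ they solve
\begin{equation}\label{MS}
\left\{
\begin{array}{l}
i\pp_t\psi=(i\nabla+A+A^e)^2\psi+(V+\phi)\psi+\gamma|\psi|^2\psi\quad\text{in }\Omega,\qquad \psi|_{\pp\Omega}=0,\\[2pt]
-\Delta\phi=\rho,\qquad \pp_t^2A-\Delta A=PJ\quad\text{in }\RR^3,
\end{array}
\right.
\end{equation}
where
\begin{equation}
\rho=|\psi|^2,\qquad J=2\im(\bar\psi D\psi),\qquad D=\nabla-i(A+A^e).
\end{equation}
Here $V(x)$ and $A^e(x)$ are external electric and magnetic potentials, $\gamma\in\RR$, and $P$ is the projection onto divergence-free fields. The speed of light has been scaled to $1$. For $\gamma=0$, (\ref{MS}) is the Maxwell--Schr\"odinger system. If $A$ and $\phi$ are dropped, it is the cubic equation with electromagnetic potential of \cite{Koo}.

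The standing waves of (\ref{MS}) are the solutions
\begin{equation}\label{sw}
\psi(x,t)=e^{-i\omega t}Q(x),\qquad A(x,t)=a(x),
\end{equation}
and we call $(Q,a)$ a bound state. One expects that any other motion loses energy by radiation until a standing wave is left. For nonlinear Schr\"odinger equations with prescribed decaying potentials, results of this type are known for small solutions. The case of one eigenvalue is treated in \cite{SW,GNT} and, with a magnetic potential, in \cite{Koo}. Several eigenvalues are allowed in \cite{TY,SW2,CM}, under a Fermi golden rule hypothesis.

For the Maxwell--Schr\"odinger system, Komech \cite{K} conjectured that \emph{all} finite energy solutions converge to standing waves, and proposed this as the dynamical content of Bohr's postulate on transitions between stationary orbits. Such global attraction has been proved for a classical extended charge under a Wiener condition \cite{KS}, and for Klein--Gordon fields with a point nonlinearity \cite{KK}. For the Maxwell--Schr\"odinger system itself, there is a global Cauchy theory \cite{GNS,NW,BT} and there are existence results for bound states \cite{CG}. Recent work on relaxation concerns the Maxwell--Bloch model \cite{KKo} and effective cascade equations \cite{ChM}. In this paper we prove a form of the conjecture for a trapped particle. As far as we know, it is the first global attraction theorem for this system with no restriction on the charge.

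We first describe the traps. Fix an open ball $\Omega_0$ centered at the origin. A \emph{domain} is a connected open subset of $\Omega_0$. For a closed subspace $\VV\subset H^1_0(\Omega_0)$, let $\Pi_\VV$ be the orthogonal projection onto $\VV$ for the Dirichlet inner product. Fix a sequence $u_j$ dense in the unit ball of $H^1_0(\Omega_0)$, and set
\begin{equation}
d(\VV,\VV')=\sum_{j\geq1}2^{-j}\|(\Pi_\VV-\Pi_{\VV'})u_j\|_{H^1_0}.
\end{equation}
This metric is complete, because a strong limit of orthogonal projections is an orthogonal projection. Let $\mathfrak C$ be the closure of the set of spaces $H^1_0(\Omega)$, where $\Omega$ is a domain. We call the elements of $\mathfrak C$ \emph{containers}. For domains, $d$-convergence is the usual convergence of shape optimization, and is equivalent to norm convergence of the resolvents of the Dirichlet Laplacians (see \cite{BB}).

\begin{assumption}\label{a1} (Trap assumption)
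The wave function takes values in a space $\VV$ of one of two types.
\begin{itemize}
\item A \emph{container}: $\VV\in\mathfrak C$. We then let $m$ be Lebesgue measure on $\Omega_0$.
\item A \emph{film}: $\VV=H^1_0(\Sigma)$, where $\Sigma$ is a connected open subset of the disc $\Omega_0\cap\{x_3=0\}$. We then let $m$ be area measure on this disc, and $D$ stands for its tangential part.
\end{itemize}
In both cases the sources of the field in $\RR^3$ are $\rho m$ and $Jm$.
\end{assumption}

Films are the standard model of planar quantum dots.

\begin{assumption}\label{a2} (Potential assumption)
The external potentials are real, and $p=(V,A^e)$ belongs to $\PP=L^2(m)\times H^1(\Omega_0;\RR^3)$.
\end{assumption}

This allows a uniform magnetic field and, in a container, Coulomb potentials of any strength. We write $\|\cdot\|_q$ for the norm of $L^q(m)$. For both types of trap,
\begin{equation}\label{emb}
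H^1(\Omega_0)\to L^q(m)\ \ (q\leq4),\qquad \VV\to L^q(m)\ \ (q\leq6)
\end{equation}
are bounded, and they are compact when the inequalities are strict.

The energy space is $\XX=\VV\times\dot H^1_\sigma(\RR^3)\times L^2_\sigma(\RR^3)$, where the index $\sigma$ means real and divergence-free. For $U=(\psi,A,\pp_tA)\in\XX$, the charge is $\|\psi\|_2^2$ and the energy is
\begin{equation}
\EE(U)=\int\Big(|D\psi|^2+V\rho+\frac\gamma2\rho^2\Big)dm+\frac12\int_{\RR^3}\big(|E|^2+|B|^2\big)dx,
\end{equation}
where $E=-\nabla\phi-\pp_tA$ and $B=\nabla\times A$. By a \emph{solution} we mean a bounded, weakly continuous function $U(t)\in\XX$ such that, with $W=V+\phi+\gamma\rho$,
\begin{eqnarray}
i\frac{d}{dt}\int\bar\varphi\psi\,dm&=&\int\big(\overline{D\varphi}\cdot D\psi+W\bar\varphi\psi\big)dm,\label{w1}\\
\frac{d}{dt}\int G\cdot\pp_tA\,dx&=&-\int\nabla G:\nabla A\,dx+\int G\cdot J\,dm\label{w2}
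\end{eqnarray}
for all $\varphi\in\VV$ and $G\in H^1_\sigma(\RR^3)$. The \emph{size} of a solution is $\sup_t\|U(t)\|_\XX$. Our results hold for all solutions, so uniqueness is not needed.

By (\ref{emb}), $\pp_t\psi$ is bounded in $\VV^*$. Also, $\VV$ is stable under multiplication by smooth functions, since this property passes to $d$-limits. So (\ref{w1}) may be tested with $f\psi$, for $f$ real and smooth, which gives $\frac{d}{dt}\int f\rho\,dm=\int\nabla f\cdot J\,dm$. Hence the charge is conserved, and Maxwell's equations hold in the sense of distributions:
\begin{equation}\label{Max}
\pp_tE=\nabla\times B-Jm,\quad \pp_tB=-\nabla\times E,\quad \nabla\cdot E=\rho m,\quad \nabla\cdot B=0.
\end{equation}

\begin{lemma}\label{lEx} (Existence of solutions)
If $\gamma\geq0$, then for every $U(0)\in\XX$ there is a solution on $\RR$ with
\begin{equation}\label{EI}
\EE(U(t))\leq\EE(U(0))\quad\text{for all }t.
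\end{equation}
\end{lemma}

Fix $\VV$, $\gamma$ and $M>0$, and let $\cS(p)\subset\VV\times\dot H^1_\sigma$ be the set of bound states of charge $M$ for the potentials $p$. We identify $(Q,a)$ with $(Q,a,0)\in\XX$.

\begin{lemma}\label{lBS} (Nonlinear bound states)
\begin{enumerate}
\item[(a)] For every $p\in\PP$, each bounded sequence in $\cS(p)$ has a subsequence which converges in norm to an element of $\cS(p)$. On each bounded subset of $\cS(p)$, the energy takes finitely many values.
\item[(b)] For $p$ in a dense $G_\delta$ subset of $\PP$, the functions $\rho$ and $J$ are the same at all points of any bounded connected subset of $\cS(p)$.
\end{enumerate}
\end{lemma}

Our main result is the following.

\begin{theorem}\label{t1} (Global attraction to solitary waves)
There is a dense $G_\delta$ set $\mathfrak R\subset\mathfrak C$ with the following property. Let $\VV$ be a container in $\mathfrak R$, or any film, and let $\gamma\in\RR$ and $M>0$.
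\begin{enumerate}
\item[(i)] Let $p\in\PP$ be arbitrary, and let $U$ be any solution on $[0,\infty)$ of charge $M$. There is a compact connected set $\cS_+\subset\cS(p)$, on which the energy is constant, and there are $(Q(t),a(t))\in\cS_+$ such that
\begin{equation}
U(t)-(Q(t),a(t),0)\wto0\quad\text{in }\XX\quad\text{as }t\to\infty.
\end{equation}
In particular, $\|\psi(t)-Q(t)\|_q\to0$ and $A(t)-a(t)\to0$ in $L^q_{\rm loc}(\RR^3)$ for all $q<6$.
\item[(ii)] For $p$ in a dense $G_\delta$ subset of $\PP$, depending on $\VV$, $\gamma$ and $M$, every such solution converges to a single standing wave. That is, there are $(Q,a)\in\cS(p)$ and $\theta(t)\in\RR$ such that
\begin{equation}
\big(e^{-i\theta(t)}\psi(t),A(t),\pp_tA(t)\big)\wto(Q,a,0)\quad\text{in }\XX.
\end{equation}
\end{enumerate}
\end{theorem}

By time reversal, the same holds as $t\to-\infty$. The theorem gives asymptotic stability of ground states of any size, for all potentials.

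\begin{corollary}\label{c1} (Asymptotic stability of ground states)
Let $\VV\neq\{0\}$ be as in Theorem \ref{t1}, and let $\gamma\geq0$, $M>0$ and $p\in\PP$. The energies of the bound states of charge $M$ form a closed discrete set $\EE_1<\EE_2<\cdots$, and $\EE_1$ is the minimum of the energy at charge $M$. For a solution of charge $M$ which satisfies (\ref{EI}), the energy on $\cS_+$ is at most $\EE(U(0))$.

Hence every such solution with $\EE(U(0))<\EE_2$ converges to the set of ground states. If a bound state is not a local minimizer of the energy at charge $M$, then there are solutions starting arbitrarily close to it which converge to a lower level.
\end{corollary}

\begin{remark}
Theorem \ref{t1} falls short of the full conjecture of \cite{K} in three respects. The particle is trapped. The convergence of $\psi$ is weak in $H^1$, not strong. Finally, the genericity in $\mathfrak C$ refers to a coarse topology: the containers that we construct are perforated at every scale. They can be obtained from any domain by removing an arbitrarily small volume (Remark \ref{rDrill}), but we prove no convergence for a given smooth solid domain. For films there is no genericity condition in (i).
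\end{remark}

As in \cite{KK}, our proof studies the limits of time translates of a solution. Call a field, or a solution, defined for all $t\in\RR$ \emph{nonradiating} if $E$ and $B$ are independent of $t$ outside $\overline{\Omega_0}$. The limits are nonradiating, and the problem is to deduce that they are standing waves. This is not true for every trap. For example, if $\VV=H^1_0(\Omega_0)$, $V$ is radial and $A^e=0$, then every radial solution has $A=0$ and is nonradiating. The Fermi golden rule and the Wiener condition are hypotheses designed to exclude such motions.

We exclude them geometrically instead. By Holmgren's theorem, a nonradiating field is exactly static in any empty channel which communicates with the exterior, however thin the channel is. On the other hand, lines have zero $H^1$ capacity, so that sufficiently thin channels are almost invisible to the Schr\"odinger equation. The time-averaged electric field lies in $W^{1,3}$, for which lines have positive capacity. Thus a fine array of channels forces the field to be almost static everywhere, while hardly changing the dynamics. The following linear theorem makes this precise. Let $L_\delta=\delta\ZZ^2\times\RR$, a lattice of parallel lines.

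\begin{theorem}\label{t2}
Let $(E,B)(t)$ be bounded and weakly continuous in $L^2(\RR^3)$, and solve Maxwell's equations with sources supported in $\overline{\Omega_0}$.
\begin{enumerate}
\item[(a)] Suppose that $(E,B)$ is defined for $t\geq0$, that $t_k\to\infty$, and that $(E,B)(t+t_k)\wto(E_\infty,B_\infty)(t)$ for each $t\in\RR$. Then $(E_\infty,B_\infty)$ is nonradiating.
\item[(b)] Suppose that $(E,B)$ is nonradiating, and that its sources $\rho$ and $J$ are functions supported in a fixed compact set disjoint from $L_\delta$. Then for $h\in C_0^\infty(\RR)$,
\begin{equation}\label{holes}
\Big\|\int h'(t)E(t)\,dt\Big\|_{L^3}\leq C\delta\,\sup_t\big(\|E\|_{L^2}+\|J\|_{L^{3/2}}+\|\rho\|_{L^3}\big),
\end{equation}
where $C$ depends only on $h$ and $\Omega_0$.
\end{enumerate}
\end{theorem}

The point of (\ref{holes}) is that $C$ does not depend on the width of the channels.

Section \ref{sLin} contains the linear part of the argument, including the proof of Theorem \ref{t2}. Theorem \ref{t1} and Corollary \ref{c1} are proved in Section \ref{sMain}. Lemmas \ref{lBS} and \ref{lEx} are proved in the appendices.

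\section{Linear estimates}\label{sLin}

We use two known unique continuation results.

\begin{lemma}\label{lHol} (Holmgren's theorem)
Let $O\subset\RR^3$ be open and connected. A distribution solution of the wave equation on $\RR\times O$ which vanishes on $\RR\times O'$, for some nonempty open $O'\subset O$, vanishes identically.
\end{lemma}

When $O$ and $O'$ are balls, this is a case of Theorem 8.6.8 of \cite{H}, since every characteristic plane meets $\RR\times O'$. The general case follows by a chain of balls. The next lemma is a special case of the main theorem of \cite{KT}.

\begin{lemma}\label{lKT} (Elliptic unique continuation)
Let $O\subset\RR^3$ be open and connected, and let $u\in H^1_{\rm loc}(O)$ solve
\begin{equation}\label{ell}
\Delta u=\nabla\cdot(W_1u)+W_2\cdot\nabla u+W_0u,
\end{equation}
with $W_1,W_2\in L^4_{\rm loc}$ and $W_0\in L^2_{\rm loc}$. If $u$ vanishes on a nonempty open set, then $u=0$.
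\end{lemma}

Adding a dummy variable gives the same statement in two dimensions.

We now show that a wave of bounded energy eventually stops moving outside the sources. The reduction to one dimension in the proof is familiar from the theory of channels of energy, see \cite{KLLS}.

\begin{lemma}\label{lExt} (Exterior waves)
Let $R>0$, and let $u$ be a smooth solution of the wave equation for $t\geq0$, $|x|\geq R$. Suppose that $u$ and each of its derivatives are bounded in $L^\infty_tL^2_x$. Suppose that $t_k\to\infty$ and that $u(x,t+t_k)\to u^\infty(x,t)$ pointwise, together with all derivatives. Then $\pp_tu^\infty=0$.
\end{lemma}

\begin{proof}
By Sobolev embedding all derivatives of $u$ are bounded, so the convergence is locally uniform. Let $Y$ be a spherical harmonic of degree $\ell$. For $r\geq R$, define
\begin{equation}
v_\ell(r,t)=r\int_{S^2}u(r\theta,t)Y(\theta)\,d\theta,\qquad v_{j-1}=\Big(\pp_r+\frac jr\Big)v_j\quad(j=\ell,\dots,1).
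\end{equation}
Define $v_j^\infty$ from $u^\infty$ in the same way. The operators $T_j=-\pp_r^2+j(j+1)r^{-2}$ satisfy $(\pp_r+j/r)T_j=T_{j-1}(\pp_r+j/r)$. Therefore
\begin{equation}\label{vj}
\pp_t^2v_j+T_jv_j=0\qquad(0\leq j\leq\ell).
\end{equation}
Each $v_j$ and its derivatives are bounded in $L^\infty_tL^2(dr)$.

For $j=0$, (\ref{vj}) is the free wave equation on a half line. So $w_+=\pp_tv_0-\pp_rv_0$ depends only on $t-r$, and $w_-=\pp_tv_0+\pp_rv_0$ depends only on $t+r$. For $r\geq R$ and $T>0$ we get
\begin{eqnarray*}
\int_0^T|w_+(r,t)|^2dt&=&\int_r^{r+T}|w_+(s,T)|^2ds\ \leq\ C,\\
\int_0^T|w_-(r,t)|^2dt&=&\int_r^{r+T}|w_-(s,0)|^2ds\ \leq\ C,
\end{eqnarray*}
with $C$ independent of $T$. Hence $\pp_tv_0(r,\cdot)\in L^2(0,\infty)$, and so $\pp_tv_0^\infty=0$.

Suppose that $\pp_tv_{j-1}^\infty=0$. Then $(\pp_r+j/r)\pp_tv_j^\infty=0$, so $\pp_tv_j^\infty=\beta(t)r^{-j}$ for some function $\beta$. Since $T_jr^{-j}=0$, equation (\ref{vj}) gives $\beta''=0$. But $v_j^\infty(r,\cdot)$ is bounded on $\RR$, so $\beta=0$. By induction $\pp_tv_\ell^\infty=0$. As $Y$ was arbitrary, the lemma follows.
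\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
(a) Let $R_0$ be the radius of $\Omega_0$. Convolve $(E,B)$ in $x$ with a mollifier supported in $|x|<\ee$. For $|x|\geq R_0+2\ee$, the result solves Maxwell's equations without sources. So each component solves the wave equation there, and its time derivatives can be written as space derivatives of the mollified fields. The hypotheses of Lemma \ref{lExt} therefore hold, and the mollified limit is independent of $t$ for $|x|\geq R_0+2\ee$. Now let $\ee\to0$.

(b) Let $N$ be the supremum in (\ref{holes}), and set
\begin{equation}
e=\int h'(t)E(t)\,dt,\qquad b=\int h''(t)B(t)\,dt.
\end{equation}
Since the field is nonradiating, $e$ and $b$ are supported in $\overline{\Omega_0}$. By Maxwell's equations,
\begin{equation}
\nabla\cdot b=0,\quad\nabla\times b=\int(h''J-h'''E)\,dt,\qquad
\nabla\cdot e=\int h'\rho\,dt,\quad\nabla\times e=b.
\end{equation}
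The field $\nabla\times b$ is supported in $\overline{\Omega_0}$, so its $L^{3/2}$ norm is at most $CN$. The Calder\'on--Zygmund and Sobolev inequalities give first $\|b\|_{L^3}\lesssim\|\nabla b\|_{L^{3/2}}\leq CN$, and then
\begin{equation}\label{W13}
\|\nabla e\|_{L^3}\leq CN.
\end{equation}

Each line of $L_\delta$ has an open tubular neighborhood which contains no sources. The union $O$ of this tube with $\RR^3\setminus\overline{\Omega_0}$ is connected. The components of $\pp_tE$ solve the wave equation on $\RR\times O$ and vanish outside $\overline{\Omega_0}$. By Lemma \ref{lHol} they vanish on $\RR\times O$. Hence $e=0$ near every line of $L_\delta$.

Write $x=(y,x_3)$. For almost every $x_3$, the function $e(\cdot,x_3)$ belongs to $W^{1,3}(\RR^2)$ and vanishes near each $y_0\in\delta\ZZ^2$. Since $3>2$, Morrey's inequality gives
\begin{equation}
\int_{|y-y_0|<\delta}|e|^3dy\leq C\delta^3\int_{|y-y_0|<\delta}|\nabla_ye|^3dy.
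\end{equation}
These discs cover the plane with bounded overlap. Summing in $y_0$ and integrating in $x_3$, we get $\|e\|_{L^3}\leq C\delta\|\nabla e\|_{L^3}$. With (\ref{W13}), this proves (\ref{holes}).
\end{proof}

The last result of this section concerns the linear Schr\"odinger equation. Let $\Omega\subset\RR^n$ be bounded, open and connected, with $n=2$ or $3$. Let $\cA\in L^4(\Omega;\RR^n)$ and $W\in L^2(\Omega;\RR)$, and put $D=\nabla-i\cA$. The form $\int|Du|^2+W|u|^2$ on $H^1_0(\Omega)$ is closed and bounded below. It defines a self-adjoint operator $\HH$ with compact resolvent. The density and the current of $u$ are $|u|^2$ and $2\im(\bar uDu)$.

\begin{lemma}\label{lStat} (Static density and current)
\begin{enumerate}
\item[(a)] Two eigenfunctions of $\HH$ with the same density and current differ by a constant phase.
\item[(b)] Let $0\neq\psi_0\in H^1_0(\Omega)$. If the density and current of $\psi(t)=e^{-it\HH}\psi_0$ are independent of $t$, then $\psi_0$ is an eigenfunction.
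\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $u,v\in H^1_0(\Omega)$ have the same density and current. Since $\bar uDu=\frac12\nabla|u|^2+i\im(\bar uDu)$, we have $\bar uDu=\bar vDv$. Multiply by $uv$, and divide by $|u|^2=|v|^2$ where this is positive. We get
\begin{equation}\label{Wr}
v\nabla u=u\nabla v\quad\text{almost everywhere,}
\end{equation}
because both sides vanish where $u=v=0$.

We claim that two eigenfunctions which satisfy (\ref{Wr}) are proportional. Eigenfunctions solve an equation of the form (\ref{ell}), and they are continuous in $\Omega$ by elliptic regularity. Take a ball on which $|v|$ is bounded below. There $\nabla(u/v)=0$, so $u=cv$ on the ball. If the eigenvalues were different, the two equations would give $u=0$ on the ball, and then $u=0$ in $\Omega$ by Lemma \ref{lKT}. So they are equal, and Lemma \ref{lKT} applied to $u-cv$ proves the claim. Part (a) follows.

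For (b), write $\psi(t)=\sum_je^{-i\omega_jt}\psi_j$, where the $\omega_j$ are the distinct eigenvalues. The series converges in $H^1_0$, uniformly in $t$. The identity (\ref{Wr}) holds with $u=\psi(t)$ and $v=\psi(s)$. Multiplying it by $e^{i\omega_jt+i\omega_ks}$ and taking mean values in $t$ and $s$, we obtain $\psi_k\nabla\psi_j=\psi_j\nabla\psi_k$. By the claim, any two nonzero $\psi_j$ are proportional. They are also orthogonal, so only one of them is nonzero.
\end{proof}

\section{Proof of the main theorem}\label{sMain}

We begin with the compactness of the set of solutions, allowing the trap and the potentials to vary.

\begin{lemma}\label{lComp} (Compactness)
Let $\VV_k\to\VV$ in $\mathfrak C$, or let $\VV_k=\VV$ be a fixed film. Let $p_k\wto p$ in $\PP$ and $\gamma_k\to\gamma$. Let $U_k$ be solutions for $(\VV_k,p_k,\gamma_k)$ of size at most $n$, defined on intervals which exhaust $\RR$. Then there is a solution $U$ on $\RR$ for $(\VV,p,\gamma)$, of size at most $n$, such that along a subsequence, for every $t$,
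\begin{equation}\label{conv}
U_k(t)\wto U(t),\qquad\psi_k(t)\to\psi(t)\ \text{ in }L^5(m),\qquad J_k(t)\wto J(t)\ \text{ in }L^{10/7}(m).
\end{equation}
Moreover $(E_k,B_k)(t)\wto(E,B)(t)$ in $L^2$. In particular, if the $U_k$ are nonradiating, so is $U$.
\end{lemma}

\begin{proof}
Integrate (\ref{w1}) from $s$ to $t$, with $\varphi=\psi_k(t)-\psi_k(s)$. This gives $\|\psi_k(t)-\psi_k(s)\|_2^2\leq C|t-s|$. Next, $\|A_k(t)-A_k(s)\|_{L^2}\leq n|t-s|$, and by (\ref{w2}) the functions $\int G\cdot\pp_tA_k$ are uniformly Lipschitz for each $G$. So the $U_k$ are equicontinuous in the weak topology. By the Arzel\`a--Ascoli theorem, a subsequence converges weakly for each $t$ to a weakly continuous $U$.

For containers, $\Pi_{\VV_k}\to\Pi_\VV$ strongly. If $v\perp\VV$, then $(v,\psi_k(t))_{H^1_0}=(\Pi_{\VV_k}v,\psi_k(t))_{H^1_0}\to0$. Hence $\psi(t)\in\VV$.

Fix $t$. By (\ref{emb}), $\psi_k\to\psi$ in $L^5(m)$ and $A_k+A_k^e\to A+A^e$ in $L^{10/3}(m)$. So their products converge in $L^2(m)$, and $D_k\psi_k\wto D\psi$ in $L^2(m)$. This gives the convergence of $J_k$. Also $\rho_k\to\rho$ in $L^{5/2}(m)$, and so $\phi_k\to\phi$ in $\dot H^1$. It follows that the fields converge weakly in $L^2$, and that $W_k\wto W$ in $L^2(m)$.

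Given $\varphi\in\VV$, take $\varphi_k=\Pi_{\VV_k}\varphi$, or $\varphi_k=\varphi$ for a film. Then $D_k\varphi_k\to D\varphi$ and $\bar\varphi_k\psi_k\to\bar\varphi\psi$ in $L^2(m)$. We can now pass to the limit in the time-integrated forms of (\ref{w1}) and (\ref{w2}), by dominated convergence.
\end{proof}

\begin{lemma}\label{lSW} (Static fields)
Let $\VV$ be a film, or let $\VV=H^1_0(\Omega)$ for a domain $\Omega$.
\begin{enumerate}
\item[(a)] A solution on $\RR$ whose electric field is independent of $t$ in all of $\RR^3$ is a standing wave.
\item[(b)] Two bound states with the same $\rho$ and $J$ differ by a constant phase.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The field $\pp_tA=-PE$ is independent of $t$. Since $A$ is bounded in $L^6$, this forces $\pp_tA=0$. By (\ref{Max}), $\rho$ and $J$ are independent of $t$, and therefore so is $W$. Thus (\ref{w1}) is a linear equation with static coefficients $\cA=A+A^e\in L^4(m)$ and $W\in L^2(m)$. Testing it with eigenfunctions shows that $\psi(t)=e^{-it\HH}\psi(0)$. Now apply Lemma \ref{lStat}(b).

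(b) The potentials $\phi$ and $a$ are determined by $\rho$ and $J$. So the two wave functions are eigenfunctions of the same operator, and Lemma \ref{lStat}(a) applies.
\end{proof}

Call a trap $\VV$ \emph{rigid} if, for all $p\in\PP$ and $\gamma\in\RR$,
\begin{enumerate}
\item[(R1)] every nonradiating solution is a standing wave;
\item[(R2)] two bound states with the same $\rho$ and $J$ differ by a constant phase.
\end{enumerate}

\begin{lemma}\label{lRig} (Rigid traps)
Every film is rigid. The rigid containers form a dense $G_\delta$ subset $\mathfrak R$ of $\mathfrak C$.
\end{lemma}

\begin{proof}
For a film, the sources lie in a closed disc. Its complement is connected and has full measure in $\RR^3$. By Lemma \ref{lHol}, a nonradiating field is then independent of $t$ in all of $\RR^3$. So Lemma \ref{lSW} gives (R1) and (R2).

We turn to containers. Let $\kappa(u,v)=\inf_\theta\|u-e^{i\theta}v\|_2$. For a solution on $\RR$, define
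\begin{equation}
\mathcal D(U)=\int_\RR e^{-|t|}\Big(\kappa(\psi(t),\psi(0))+\|A(t)-A(0)\|_{L^2(\Omega_0)}\Big)dt.
\end{equation}
This quantity is continuous under the convergence in Lemma \ref{lComp}.

We first check that a nonradiating solution is a standing wave if and only if $\mathcal D(U)=0$. Suppose that $\mathcal D(U)=0$. Then $\psi(t)=c(t)\psi(0)$ with $|c(t)|=1$, so $\phi$ is static. Hence $\pp_tA=-E-\nabla\phi$ is independent of $t$ outside $\overline{\Omega_0}$, and it vanishes there because $A$ is bounded. It also vanishes in $\Omega_0$, so $A$ is static. If $\psi(0)\neq0$, then (\ref{w1}) with $\varphi=\psi(0)$ gives $c(t)=e^{-i\omega t}$. The converse is clear.

For $n\geq1$, let $\mathfrak B_n$ be the set of containers for which there exist $p$ and $\gamma$, with $\|p\|_\PP\leq n$ and $|\gamma|\leq n$, such that one of the following holds:
\begin{enumerate}
\item[(B1)] there is a nonradiating solution of size at most $n$ with $\mathcal D(U)\geq1/n$;
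\item[(B2)] there are two standing waves of size at most $n$, with the same $\rho$ and $J$, such that $\kappa(Q,Q')\geq1/n$.
\end{enumerate}
A container is rigid exactly when it lies in no $\mathfrak B_n$. By Baire's theorem, it suffices to show that each $\mathfrak B_n$ is closed and has empty interior.

Let $\VV_k\in\mathfrak B_n$ converge to $\VV$. After passing to a subsequence, the corresponding $p_k$ converge weakly, the $\gamma_k$ converge, and the same alternative holds for all $k$. Apply Lemma \ref{lComp}. The size bound, the absence of radiation and the value of $\mathcal D$ pass to the limit, and so (B1) does. In particular, limits of standing waves are standing waves. By (\ref{conv}), (B2) also passes to the limit. So $\mathfrak B_n$ is closed.

The spaces $H^1_0(\Omega)$, with $\Omega$ a domain, are dense in $\mathfrak C$. To show that $\mathfrak B_n$ has empty interior, it is therefore enough to approximate each of them by containers outside $\mathfrak B_n$. Only finitely many lines of $L_{1/k}$ meet $\Omega$, and lines have zero capacity in $\RR^3$. So $\Omega\setminus L_{1/k}$ is connected, and $C_0^\infty(\Omega\setminus L_{1/k})$ is dense in $H^1_0(\Omega)$. Exhaust $\Omega\setminus L_{1/k}$ by relatively compact smooth domains. The corresponding projections converge strongly to the projection onto $H^1_0(\Omega)$. We can thus choose smooth domains $\Omega^k$ with
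\begin{equation}\label{drill}
\overline{\Omega^k}\subset\Omega\setminus L_{1/k},\qquad d\big(H^1_0(\Omega^k),H^1_0(\Omega)\big)<\frac1k,\qquad|\Omega\setminus\Omega^k|<\frac1k.
\end{equation}
We claim that $H^1_0(\Omega^k)\notin\mathfrak B_n$ for all large $k$.

Suppose not. By Lemma \ref{lSW}(b), alternative (B2) is impossible for a domain. So along a subsequence there are nonradiating solutions $U_k$ in $\Omega^k$, with size and parameters bounded by $n$, such that $\mathcal D(U_k)\geq1/n$. By Lemma \ref{lComp}, a further subsequence converges to a solution $U$ in $\Omega$ with $\mathcal D(U)\geq1/n$.

By (\ref{emb}), the quantities $\|E_k\|_{L^2}$, $\|J_k\|_{3/2}$ and $\|\rho_k\|_3$ are bounded uniformly in $k$ and $t$. The sources are supported in $\overline{\Omega^k}$, which is disjoint from $L_{1/k}$. Theorem \ref{t2}(b) now gives, for every $h\in C_0^\infty(\RR)$,
\begin{equation}
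\Big\|\int h'(t)E_k(t)\,dt\Big\|_{L^3}\leq\frac{C(n,h)}{k}.
\end{equation}
Letting $k\to\infty$, we find $\int h'(t)E(t)\,dt=0$. So $E$ is independent of $t$ in all of $\RR^3$. By Lemma \ref{lSW}(a), $U$ is a standing wave, which contradicts $\mathcal D(U)\geq1/n$. This proves the claim, and the lemma.
\end{proof}

\begin{remark}\label{rDrill}
The claim after (\ref{drill}) shows that in the smooth domain $\Omega^k$, with $k$ large, every nonradiating solution whose size and parameters are bounded by $n$ has $\mathcal D(U)<1/n$.

It also gives a direct construction of rigid containers. Given a domain $\Omega$ and $\ee>0$, choose inductively domains $\Omega\supset\Omega_1\supset\Omega_2\supset\cdots$ such that $\VV_n=H^1_0(\Omega_n)$ has distance $r_n>0$ from $\mathfrak B_n$. At step $n$, remove volume less than $2^{-n}\ee$, and move by less than $2^{-n}\min(\ee,r_1,\dots,r_{n-1})$ in the metric $d$. The limit $\bigcap_n\VV_n$ lies in no $\mathfrak B_n$, so it is rigid. It is within distance $\ee$ of $H^1_0(\Omega)$, and the total volume removed is less than $\ee$.
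\end{remark}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\VV$ be rigid, and let $U$ be a solution on $[0,\infty)$ of charge $M$. Let $\cS_+$ be the set of weak limits of $U(t_k)$, over all sequences $t_k\to\infty$. Closed balls of $\XX$ are compact and metrizable in the weak topology, and $U$ is bounded and weakly continuous. So $\cS_+$ is nonempty, weakly compact and weakly connected, and the distance from $U(t)$ to $\cS_+$ in a weak metric tends to zero.

Suppose that $U(t_k)$ converges weakly. By Lemma \ref{lComp}, a subsequence of the translates $U(\cdot+t_k)$ converges to a solution $U_\infty$ on $\RR$. It has charge $M$, by (\ref{conv}). It is nonradiating, by Theorem \ref{t2}(a). So it is a standing wave, by (R1). Hence $\cS_+\subset\cS(p)$.

By Lemma \ref{lBS}(a), $\cS_+$ is compact in norm, so the weak and norm topologies agree on it. It is therefore connected in norm. The energy is continuous and takes finitely many values on $\cS_+$, so it is constant there. Let $(Q(t),a(t))$ be a point of $\cS_+$ nearest to $U(t)$ in the weak metric. This gives the weak convergence in (i). The strong convergence follows from (\ref{emb}) and Rellich's theorem.

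Now let $p$ belong to the set in Lemma \ref{lBS}(b). Then all points of $\cS_+$ have the same $\rho$ and $J$. By (R2), $\cS_+\subset\{(e^{i\theta}Q,a):\theta\in\RR\}$ for one bound state $(Q,a)$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
By (\ref{coer}) below, the energy at charge $M$ is bounded below and has bounded sublevel sets. By the proof of Lemma \ref{lComp}, it is weakly lower semicontinuous, and the charge is weakly continuous. So the minimum is attained, and a minimizer is a bound state. The levels form a closed discrete set by Lemma \ref{lBS}(a). Lower semicontinuity and (\ref{EI}) bound the energy on $\cS_+$ by $\EE(U(0))$. Finally, a bound state which is not a local minimizer is a limit of data with the same charge and lower energy. We apply Lemma \ref{lEx} to these data.
\end{proof}

\appendix
\section{Nonlinear bound states}

We prove Lemma \ref{lBS}. The use of analyticity to control critical values follows \cite{FNSS,Si}.

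\medskip
\noindent\textit{Compactness.}
Let $Y=\VV\times\dot H^1_\sigma$, regarded as a real Hilbert space with the Dirichlet inner products. Let $\mathcal F(p;Q,a)=\EE(Q,a,0)$. This is a continuous polynomial on $\PP\times Y$. The bound states of charge $M$ are its critical points on $\{\|Q\|_2^2=M\}$, and $\omega$ is the Lagrange multiplier. With $\cA=a+A^e$, the equations are
\begin{eqnarray*}
\int\nabla\bar\varphi\cdot\nabla Q\,dm&=&\int\Big(i\nabla\bar\varphi\cdot\cA Q-\bar\varphi\big(i\cA\cdot\nabla Q+(|\cA|^2+W-\omega)Q\big)\Big)dm,\\
\int\nabla G:\nabla a\,dx&=&\int G\cdot J\,dm
\end{eqnarray*}
for all $(\varphi,G)\in Y$. By the Riesz theorem we can write them as
\begin{equation}\label{fix}
(Q,a)=\mathcal K(p,Q,a,\omega),\qquad\|Q\|_2^2=M,
\end{equation}
where $\mathcal K$ is a continuous polynomial map.

Let $(p,Q,a,\omega)$ range over a bounded set. By (\ref{emb}), $\cA Q$ stays in a compact subset of $L^2(m)$. The coefficient of $\bar\varphi$ is bounded in $L^{4/3}(m)$, which embeds compactly in $\VV^*$. The current is bounded in $L^{3/2}(m)$, which embeds compactly in $\dot H^{-1}(\RR^3)$. So $\mathcal K$ is a compact map. Also, taking $\varphi=Q$ shows that $\omega$ is a polynomial function of $(p,Q,a)$ on the solution set. We conclude:
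\begin{quote}
$(*)$ If $p_k\to p$ in $\PP$, then every bounded sequence $(Q_k,a_k)\in\cS(p_k)$ has a subsequence converging in norm to an element of $\cS(p)$.
\end{quote}

\noindent\textit{Energy levels.}
Fix $p$ and a direction $q=(q_V,q_A)$ in $\PP$. Let $Z$ be the set of $(s,Q,a,\omega)$ which solve (\ref{fix}) for the potentials $p+sq$. The derivative of a smooth compact map is compact, so $Z$ is the zero set of a real analytic map with Fredholm derivative. By the Lyapunov--Schmidt reduction, each point of $Z$ has a neighborhood in $Z$ which is the image, under an analytic embedding, of a real analytic subset of an open set in some $\RR^N$. A real analytic set is a locally finite union of connected analytic submanifolds (see \cite{BM}, Section 2). So each point of $Z$ has a neighborhood covered by finitely many connected analytic manifolds $Z_\alpha\subset Z$. By separability, countably many of these manifolds cover $Z$.

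The charge is constant on $Z_\alpha$, and its points are constrained critical points. Hence
\begin{equation}\label{leg}
d\mathcal F=\mu_q\,ds\ \text{ on }Z_\alpha,\qquad\text{where}\quad\mu_q=\int(q_V\rho-q_A\cdot J)\,dm.
\end{equation}
For $q=0$, this says that $\mathcal F$ is constant on each $Z_\alpha$. By $(*)$, the bound states in a bounded set are covered by finitely many of these manifolds. This proves part (a).

\medskip
\noindent\textit{Generic potentials.}
Taking the exterior derivative of (\ref{leg}) gives $d\mu_q\wedge ds=0$ on $Z_\alpha$. By Sard's theorem, almost every $s_0$ is a regular value of $s$ on every $Z_\alpha$. For such $s_0$, the set $Z_\alpha\cap\{s=s_0\}$ is a manifold, and $d\mu_q$ vanishes along it. So $\mu_q$ takes only countably many values on $\cS(p+s_0q)$.

Let $\mathcal N_{q,n}$ be the set of $p\in\PP$ for which the values of $\mu_q$ on $\{(Q,a)\in\cS(p):\|(Q,a)\|_Y\leq n\}$ include an interval of length $1/n$. This set is closed, by $(*)$ and the continuity of $\mu_q$ in $(p,Q,a)$. It has empty interior, by the previous paragraph. Let $q$ range over a countable dense subset of $\PP$, and $n$ over the positive integers. By Baire's theorem, the complement of the union of the $\mathcal N_{q,n}$ is a dense $G_\delta$ set. For $p$ in this set, each $\mu_q$ is constant on every bounded connected subset of $\cS(p)$. Since the $q$ are dense, $\rho$ and $J$ are constant there. This proves part (b). \qed

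\section{Existence of solutions}

We prove Lemma \ref{lEx} by the usual compactness method (compare \cite{GNS}). Let $\gamma\geq0$ and $\|\psi\|_2^2\leq M$. By interpolation, (\ref{emb}) and the diamagnetic inequality,
\[
\|\psi\|_4\leq\|\psi\|_2^{1/4}\|\psi\|_6^{3/4}\leq C_M\|D\psi\|_2^{3/4}.
\]
Hence $|\int V\rho\,dm|\leq C_M\|V\|_2\|D\psi\|_2^{3/2}$, and therefore
\begin{equation}\label{coer}
\|D\psi\|_2^2+\|\nabla A\|_{L^2}^2+\|\pp_tA\|_{L^2}^2\leq2\EE(U)+C(M,V).
\end{equation}
Since $\|\nabla\psi\|_2\leq\|D\psi\|_2+\|A+A^e\|_4\|\psi\|_4$, the charge and the energy together bound $\|U\|_\XX$.

Choose increasing finite-dimensional subspaces $\VV_k\subset\VV$ and $\mathcal G_k\subset H^1_\sigma$ with dense unions. Solve (\ref{w1}) and (\ref{w2}) for $(\psi,A)\in\VV_k\times\mathcal G_k$, with test functions in the same spaces, and with data converging to $U(0)$ in $\XX$. This is a system of ordinary differential equations. Testing it with $\psi$, $\pp_t\psi$ and $\pp_tA$ shows that it conserves charge and energy. By (\ref{coer}), its solutions are global and uniformly bounded in $\XX$.

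The proof of Lemma \ref{lComp} applies to these approximations, with test functions taken first from the dense unions. It gives a solution $U$ on $\RR$ with the prescribed data. Inequality (\ref{EI}) follows from the weak lower semicontinuity of the energy. \qed

\begin{thebibliography}{99}
\bibitem{BT} I. Bejenaru and D. Tataru, Global wellposedness in the energy space for the Maxwell--Schr\"odinger system, \emph{Comm. Math. Phys.} 288 (2009), 145--198.
\bibitem{BM} E. Bierstone and P. D. Milman, Semianalytic and subanalytic sets, \emph{Publ. Math. IH\'ES} 67 (1988), 5--42.
\bibitem{BB} D. Bucur and G. Buttazzo, \emph{Variational Methods in Shape Optimization Problems}, Birkh\"auser, 2005.
\bibitem{ChM} T. Chen and A. Mezher, Trapped bosons in mean field QED, nonlinear resonance cascades and dynamical BEC formation, arXiv:2604.11756.
\bibitem{CG} G. M. Coclite and V. Georgiev, Solitary waves for Maxwell--Schr\"odinger equations, \emph{Electron. J. Differential Equations} (2004), no. 94.
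\bibitem{CM} S. Cuccagna and M. Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, \emph{Ann. PDE} 7 (2021); arXiv:2004.01366.
\bibitem{FNSS} S. Fu\v{c}\'{\i}k, J. Ne\v{c}as, J. Sou\v{c}ek and V. Sou\v{c}ek, \emph{Spectral Analysis of Nonlinear Operators}, Lecture Notes in Math. 346, Springer, 1973.
\bibitem{GNS} Y. Guo, K. Nakamitsu and W. Strauss, Global finite-energy solutions of the Maxwell--Schr\"odinger system, \emph{Comm. Math. Phys.} 170 (1995), 181--196.
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves, \emph{Int. Math. Res. Not.} (2004), 3559--3584.
\bibitem{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{KLLS} C. Kenig, A. Lawrie, B. Liu and W. Schlag, Channels of energy for the linear radial wave equation, \emph{Adv. Math.} 285 (2015), 877--936.
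\bibitem{KT} H. Koch and D. Tataru, Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients, \emph{Comm. Pure Appl. Math.} 54 (2001), 339--360.
\bibitem{K} A. I. Komech, On quantum jumps and attractors of the Maxwell--Schr\"odinger equations, \emph{Ann. Math. Qu\'ebec} 46 (2022), 139--159.
\bibitem{KK} A. I. Komech and A. A. Komech, Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field, \emph{Arch. Ration. Mech. Anal.} 185 (2007), 105--142.
\bibitem{KKo} A. I. Komech and E. A. Kopylova, On single-frequency asymptotics for the Maxwell--Bloch equations: pure states, arXiv:2603.17888.
\bibitem{KS} A. I. Komech and H. Spohn, Long-time asymptotics for the coupled Maxwell--Lorentz equations, \emph{Comm. Partial Differential Equations} 25 (2000), 559--584.
\bibitem{Koo} E. Koo, Asymptotic stability of small solitary waves for nonlinear Schr\"odinger equations with electromagnetic potential in $\RR^3$, arXiv:1012.0092.
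\bibitem{NW} M. Nakamura and T. Wada, Global existence and uniqueness of solutions to the Maxwell--Schr\"odinger equations, \emph{Comm. Math. Phys.} 276 (2007), 315--339.
\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983), 525--571.
\bibitem{SW} A. Soffer and M. I. Weinstein, Multichannel nonlinear scattering for nonintegrable equations, \emph{Comm. Math. Phys.} 133 (1990), 119--146.
\bibitem{SW2} A. Soffer and M. I. Weinstein, Selection of the ground state for nonlinear Schr\"odinger equations, \emph{Rev. Math. Phys.} 16 (2004), 977--1071.
\bibitem{TY} T.-P. Tsai and H.-T. Yau, Asymptotic dynamics of nonlinear Schr\"odinger equations: resonance-dominated and dispersion-dominated solutions, \emph{Comm. Pure Appl. Math.} 55 (2002), 153--216.
\end{thebibliography}

\end{document}
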